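\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}

\title[The formal principle for generic neighborhoods]{The formal principle for generic neighborhoods of compact Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Grauert's formal principle holds on an open and dense set of neighborhoods of a compact Riemann surface $C$, in any codimension, when the normal bundle $N_C$ has a subbundle $F$ with $\deg F+\deg N_C>0$. The normal bundle may be \emph{indefinite}. This follows from a dichotomy valid for all normal bundles: a neighborhood is either \emph{semi-negative} or a limit of \emph{concave} neighborhoods, on which all formal mappings converge.
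\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a compact connected Riemann surface of genus $g$. A \emph{neighborhood} of $C$ is the germ along $C$ of a complex manifold $M$ containing $C$. We write $d$ for the codimension, $\cI$ for the ideal sheaf, and $N_C$ for the normal bundle of $C$ in $M$. The \emph{formal principle} holds for $M$ if every neighborhood formally isomorphic to $M$ is biholomorphic to $M$. It holds \emph{with convergence} if all such formal isomorphisms converge. Grauert~\cite{Gr} and Hironaka--Rossi~\cite{HR} established the formal principle when $C$ is exceptional, that is, contractible to a point. This covers negative $N_C$. Following work of Griffiths~\cite{Gri}, Commichau and Grauert~\cite{CG} established it with convergence for positive $N_C$; see also Hirschowitz~\cite{Hi}, Steinbi\ss~\cite{St} and Kosarew~\cite{Ko}. Gong and Stolovitch~\cite{GS2} combined such theorems with a formal normal form to classify the neighborhoods of a compact manifold whose normal bundle is weakly negative or $2$-positive.

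For $d=1$ these theorems leave out only the case $\deg N_C=0$. For $d>1$ they leave out a far larger class, the \emph{indefinite} normal bundles, which have a subbundle of positive degree and a quotient of negative degree. To our knowledge, no general result is available for them unless $C$ is contracted by a holomorphic mapping.

Two neighborhoods \emph{agree to order $m$} if their spaces $(C,\cO/\cI^{m+1})$ are isomorphic by a mapping that is the identity on $C$. The sets of neighborhoods that agree with a given one to a given order form the basis of a topology. Our main result is the following.

\begin{thm}\label{main}
Let $N$ be a holomorphic vector bundle on $C$ that has a subbundle $F$, possibly $F=N$, with
\begin{equation}\label{ineq}
\deg F+\deg N>0.
\end{equation}
Then the formal principle holds with convergence on an open and dense set of the neighborhoods of $C$ with normal bundle $N$.
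\end{thm}

The theorem applies to every bundle of positive degree and to every unstable bundle of degree zero, such as $\cO(1)\oplus\cO(-1)$ on $\PP^1$. Condition \eqref{ineq} reverses an inequality for exceptional curves of the kind found by Nakayama~\cite{Na2} and Ando~\cite{An}. Convergence can fail outside the open dense set, and it does fail for the zero section of $\cO(1)\oplus\cO(-1)$.

Theorem~\ref{main} comes from a structure theorem in which the normal bundle is arbitrary. Roughly speaking, $M$ is \emph{semi-negative} if $C$ becomes exceptional once a point is blown up with an arbitrarily small weight. It is \emph{concave} if a modification of a finite cover of $M$ carries a divisor over $C$ whose conormal bundle is pseudoeffective on none of its components. See Definitions~\ref{def-sn} and~\ref{def-conc}. For $d=1$ the two conditions read $\deg N_C\leq0$ and $\deg N_C>0$.

\begin{thm}\label{structure}
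Let $M$ be a neighborhood of $C$.
\begin{enumerate}
\item[(a)] If $M$ is concave, then every formal mapping from $M$ along $C$ into a complex manifold converges. In particular, the formal principle holds with convergence.
\item[(b)] If $M$ is concave, then so is every neighborhood that agrees with $M$ to a sufficiently high order, and $M$ is not semi-negative.
\item[(c)] If $M$ is not semi-negative, then for every $m$ there is a concave neighborhood that agrees with $M$ to order $m$.
\end{enumerate}
\end{thm}

Thus the concave neighborhoods are open and dense among those that are not semi-negative. Part (a) extends the theorem of Commichau--Grauert for curves, and it rests on the same Hartogs phenomenon. The heart of the paper is part (c). There the concave neighborhood is obtained by regluing $M$ at one point with an explicit triangular mapping (Theorem~\ref{reglue}). As a consequence, the formal invariants of~\cite{GS2} classify generic neighborhoods holomorphically whenever \eqref{ineq} holds (Corollary~\ref{classif}).

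We prove nothing about semi-negative neighborhoods in which $C$ is not exceptional. For $d=1$ they are the subject of Ueda's theory~\cite{Ue}, and the formal principle can fail for them; see Arnol'd~\cite{Ar}, Loray--Touzet--Voronin~\cite{LTV} and Filip--Tosatti~\cite{FT}. For flat normal bundles under small divisor conditions, see~\cite{GS1}. A generic statement of another kind is due to Hwang~\cite{Hw} and Hong--Hwang~\cite{HH}. They treat general members of families of submanifolds with globally generated normal bundle, whereas here the curve need not move and the ambient manifold varies. Regluing has also been used to produce neighborhoods with few meromorphic functions or foliations; see Falla Luza--Rosas~\cite{FR} and the references there.

The paper is organized as follows.

In Section 2, we define the two classes of neighborhoods and prove Theorem~\ref{structure}\,(b). In Section 3, we prove part (a). In Section 4, we use multiplier ideals to find an ideal of controlled slope along an exceptional curve. In Section 5, we bound the contact of an ideal with algebraic hypersurfaces after a change of coordinates. In Section 6, we prove part (c) by blowing up $M$ until $C$ is barely exceptional and playing these two estimates against each other. In Section 7, we deduce Theorem~\ref{main} and give examples.

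\section{Semi-negative and concave neighborhoods}

In this section, we give the definitions and establish their first properties. All ideals are coherent, and all spaces over $M$ are germs along the preimage of $C$.

A \emph{cover} of $M$ is a finite holomorphic mapping $\pi\colon M'\to M$, where $M'$ is a neighborhood of the connected curve $C'=\pi^{-1}(C)$, that has the form $(u,w)\mapsto(u^k,w)$ in local coordinates in which the curves are given by $w=0$. Every finite mapping $C'\to C$ extends to a cover branched along prescribed hypersurfaces transverse to $C$. Indeed, the complement of these hypersurfaces in a small tube retracts to the complement of the branch values in $C$. In particular, for any $k$ and any two points of $C$, there is a cyclic cover of degree $k$ that is totally ramified over these points and unramified elsewhere.

If we blow up $M$ at $p\in C$ and take the germ along the strict transform of $C$, we get a new neighborhood of $C$. It has coordinates $(z,w/z)$ near $p$ and normal bundle $N_C(-p)$.

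\begin{defn}\label{def-sn}
We call $M$ \emph{semi-negative} if, for every cover $M'\to M$ and every point $p'\in C'$ that is the only preimage of its image, $C'$ becomes exceptional when $p'$ is blown up.
\end{defn}

A \emph{model} $f\colon Y\to M$ is a cover $M'\to M$ preceded by the blow-up $Y\to M'$ of an ideal with zero set $C'$, such that $Y$ is smooth and $E=f^{-1}(C)$ is a simple normal crossing divisor. The divisor $E$ is connected, and its components $E_i$ are projective. We denote by $h$ the numerical class on $E_i$ of the pull-back of a point of $C$.

\begin{defn}\label{def-conc}
We call $M$ \emph{concave} if some model carries a non-zero effective real divisor $G$, supported in $E$, such that $-G|_{E_i}$ is not pseudoeffective for any component $E_i$ of $G$.
\end{defn}

If $N_C$ is ample, then $M$ is concave, since we may take for $G$ the exceptional divisor of the blow-up of $C$.

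\begin{lemma}\label{kkm}
Let $Y\to M$ be a model.
\begin{enumerate}
\item[(a)] If $Y$ carries a divisor as in Definition~\ref{def-conc}, then it carries one that has a positive integer coefficient on every component of $E$.
\item[(b)] Suppose that $M$ is not concave, and let $\{E_i\}_{i\in T}$ be a non-empty set of components with connected union. Then there is a real divisor $G=\sum_{i\in T}a_iE_i$, with all $a_i>0$, such that $-G|_{E_i}$ is pseudoeffective for every $i\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two facts. The pseudoeffective cone of $E_j$ is closed. If $G$ is effective and $E_j$ meets the support of $G$ without being contained in it, then $-G|_{E_j}$ is not pseudoeffective.

(a) We add small multiples of adjacent components one at a time, approximate by a rational divisor, and clear denominators.

(b) Let $\Delta$ be the simplex spanned by the $E_i$ with $i\in T$. Let $K_i\subset\Delta$ be the closed set of those $G$ for which $-G|_{E_i}$ is pseudoeffective. Since $M$ is not concave, each $G\in\Delta$ lies in $K_i$ for some component $E_i$ of $G$. Hence the face spanned by any $T'\subset T$ is covered by the $K_i$ with $i\in T'$. By the Knaster--Kuratowski--Mazurkiewicz lemma~\cite{KKM}, the sets $K_i$ have a common point $G$. The second fact and connectedness show that all its coefficients are positive.
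\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}\,(b)]
Fix a model $Y\to M'\to M$ and a divisor $G=\sum a_iE_i$ as in Lemma~\ref{kkm}\,(a). Let $\fc$ be the ideal that is blown up, and suppose that it contains the $n$-th power of the ideal of $C'$.

Let $M^*$ agree with $M$ to an order $m\geq3n$. Cover $C$ by two Stein open sets that overlap in an annulus containing no branch value. Stein curves have tubular neighborhoods~\cite{Siu}, so over each of the two sets the given isomorphism of order $m$ extends to a biholomorphism. Thus $M^*$ is obtained by regluing $M$ along the annulus with a mapping $\Phi$ that is the identity modulo $\cI^{m+1}$.

The mapping $\Phi$ lifts to $M'$, and there $\Phi^*\varphi-\varphi\in\fc^3$ for every local function $\varphi$. Hence $\Phi$ preserves $\fc$ and lifts to $Y$. If $c_1,c_2,\dots$ generate $\fc$ and $c_j$ generates $\fc\cO_Y$ on a chart, then $\Phi^*(c_i/c_j)-c_i/c_j\in\fc^2\cO_Y$. So the lift is the identity on the divisor $2E$. Regluing $Y$ therefore gives a model of $M^*$ with the same components $E_i$ and the same line bundles $\cO(E_j)|_{E_i}$. Hence $M^*$ is concave.

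Now suppose that $M$ is also semi-negative. Choose $p\in C$ such that no $E_i$, and no component of any $E_i\cap E_j$, is mapped to $p$. Take a cyclic cover of degree $k$ that is totally ramified over $p$, and blow up the point over $p$. The curve is then exceptional, so some non-zero holomorphic function vanishes on it. The product of the Galois conjugates of its Taylor series is a non-zero formal function $\varphi$ on $M$ along $C\setminus\{p\}$, vanishing on the curve. Near $p$ we have $\varphi=\sum\varphi_Q(z)w^Q$, where $\varphi_Q$ has a pole of order at most $|Q|/k$. The powers of $\varphi$ have the same properties.

Let $\kappa=\min_i(\ord_{E_i}\varphi)/a_i$, and let $E_i$ attain the minimum. Replacing $\varphi$ by a power, we may assume that $\kappa$ is a multiple of $k$. The terms with $|Q|>\kappa a_i$ do not contribute to the leading coefficient of $\varphi$ along $E_i$. This coefficient is therefore a non-zero meromorphic section of $\cO(-\kappa G)|_{E_i}$ whose polar divisor is at most $\kappa a_i/k$ times the fiber over $p$. So $-G|_{E_i}+(a_i/k)h$ is pseudoeffective for some $i$. This is impossible for large $k$.
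\end{proof}

\section{Convergence of formal mappings}

In this section, we prove Theorem~\ref{structure}\,(a). We show that a divergent mapping would produce a positive current in the class of $-G|_{E_i}$ for some $i$.

Let $\Psi$ be a formal mapping from $M$ along $C$ into a complex manifold. Fix a model $f\colon Y\to M$ and $G=\sum a_iE_i$ as in Lemma~\ref{kkm}\,(a). By a theorem of Eakin and Harris~\cite{EH}, a formal power series converges if its composition with a holomorphic germ of maximal generic rank converges. Since $f(E)=C$, it suffices to show that $\Psi\circ f$ converges at every point of $E$.

Choose finitely many coordinate polydiscs $U_\alpha=\{|\zeta_j|<2\}$ in $Y$ such that the smaller polydiscs $U'_\alpha=\{|\zeta_j|<1/2\}$ cover $E$. We require that $E\cap U_\alpha=\{\zeta_1\cdots\zeta_l=0\}$ and that this set is mapped into one chart of the target. When working in $U_\alpha$, we number the components so that $E_i=\{\zeta_i=0\}$ for $i\leq l$. Then $\Psi\circ f$ is given by a vector-valued series
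$$
\Psi_\alpha=\sum_Qc_Q\zeta^Q=\sum_{n\geq0}c_{i,n}(\zeta')\zeta_i^n,
$$
where $\zeta'$ denotes the variables other than $\zeta_i$ and $c_{i,n}$ is holomorphic on $E_i\cap U_\alpha$. Define the plurisubharmonic functions
$$
\phi_{\alpha,i,k}=\max_{1\leq n\leq a_ik}\frac{a_i}{n}\log|c_{i,n}|.
$$
Let $E_i^\circ$ be the set of points of $E_i$ that lie on no other component. It contains the torus $T_{\alpha,i}=\{\zeta_i=0,\ |\zeta_j|=1\text{ for }j\neq i\}$. Put
$$
A_k=\max\Bigl\{0,\ \max_{\alpha,i}\sup_{T_{\alpha,i}}\phi_{\alpha,i,k}\Bigr\},\qquad\kappa(Q)=\min_{i\leq l}Q_i/a_i.
$$
Cauchy's inequalities, applied on the torus of an index that attains $\kappa(Q)$, give
\begin{equation}\label{cauchy}
|c_Q|\leq Ke^{A_k\kappa(Q)}\qquad\text{if }\kappa(Q)\leq k,
\end{equation}
with $K$ independent of $k$ and $Q$. If the non-decreasing sequence $A_k$ is bounded, then $\Psi_\alpha$ converges near $E\cap U'_\alpha$ and we are done. So we assume that $A_k\to\infty$.

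\smallskip
\emph{Step 1: an upper bound.} On $E_i\cap U'_\alpha$ let $b=\prod_{j\leq l,\,j\neq i}|2\zeta_j|^{a_j}$. If $Q_i=n\leq a_ik$, then $0\leq\kappa(Q)\leq n/a_i$ and $|(\zeta')^{Q'}|\leq2^{-|Q'|}b^{\kappa(Q)}$. Summing \eqref{cauchy} over $Q'$, we get $|c_{i,n}|\leq2^dK\max\{1,e^{A_k}b\}^{n/a_i}$. Hence
\begin{equation}\label{upper}
\phi_{\alpha,i,k}-A_k\leq K'+\max\{-A_k,\log b\}\qquad\text{on }E_i\cap U'_\alpha.
\end{equation}

\smallskip
\emph{Step 2: change of charts.} Let $y\in E_i^\circ\cap U_\alpha\cap U_\beta$ and $t=|\partial\zeta_i^\beta/\partial\zeta_i^\alpha(y)|$. Suppose that $\phi_{\beta,i,k}\leq A_k+c$ on a fixed neighborhood of $y$ in $E_i$ for all large $k$. We claim that for every $\theta\in(0,1)$,
\begin{equation}\label{change}
\phi_{\alpha,i,k}\leq A_k+c+a_i\log t-2a_i\log\theta
\end{equation}
on a fixed smaller neighborhood of $y$ for all large $k$.

Put $\rho_k=e^{-(A_k+c)/a_i}$, so that $\rho_k\to0$. Let $\Psi_\beta^k$ be the sum of the terms of $\Psi_\beta$ of degree at most $a_ik$ in $\zeta_i^\beta$. For $\zeta'$ near $y$ and $|\zeta_i^\beta|\leq\theta\rho_k$, the term of degree $n\geq1$ is bounded by $\theta^n$, and it tends to zero as $k\to\infty$. So $\Psi^k_\beta-c^\beta_{i,0}\to0$ uniformly on these sets. After shrinking the neighborhood of $y$, we can therefore compose $\Psi_\beta^k$ with the transition mapping of the target, for large $k$, and the composition takes values in a ball of radius $1$. It has the same coefficients as $\Psi_\alpha$ up to degree $a_ik$ in $\zeta_i^\alpha$. For large $k$, its domain contains the discs of radius $\theta^2\rho_k/t$ in the $\zeta_i^\alpha$-direction centered at the points of $E_i$ close to $y$. Cauchy's inequalities on these discs give \eqref{change}.

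\smallskip
\emph{Step 3: the limit.} By \eqref{upper} and \eqref{change}, the functions $\phi_{\alpha,i,k}-A_k$ are locally uniformly bounded above on $E_i^\circ\cap U_\alpha$. Let $\phi_{\alpha,i}$ be the upper semicontinuous regularization of their upper limit. It is plurisubharmonic or identically $-\infty$. Hartogs' lemma and \eqref{change}, used in both directions, give
$$
\phi_{\alpha,i}=\phi_{\beta,i}+a_i\log|\partial\zeta_i^\beta/\partial\zeta_i^\alpha|.
$$
Let $s_\alpha=\zeta_1^{a_1}\cdots\zeta_l^{a_l}$ be the local equation of $G$, and put $\psi_\alpha=\phi_{\alpha,i}-\log|s_\alpha/\zeta_i^{a_i}|$. Then $\psi_\alpha-\psi_\beta=\log|s_\beta/s_\alpha|$. By \eqref{upper}, $\psi_\alpha$ is bounded above on $E_i^\circ\cap U'_\alpha$, so it extends plurisubharmonically to $E_i\cap U'_\alpha$. Unless they are all identically $-\infty$, the $\psi_\alpha$ define a closed positive current in the class of $-G|_{E_i}$. This class is not pseudoeffective, so $\phi_{\alpha,i}\equiv-\infty$ for all $\alpha$ and $i$.

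Hartogs' lemma now shows that $\phi_{\alpha,i,k}-A_k\to-\infty$ uniformly on each torus $T_{\alpha,i}$. This contradicts the definition of $A_k$ and completes the proof.\qed

\section{Ideals along an exceptional curve}

In this section, we attach to an exceptional curve an ideal whose numerical invariants are controlled by $g$ and $\deg N_C$. Let $H$ be the line bundle of a hypersurface that meets $C$ transversally at one point.

For a coherent sheaf $\mathcal F$ on $M$, let $\mu(\mathcal F)$ be the least slope of a non-zero locally free quotient of $\mathcal F|_C$, or $+\infty$ if there is none. Passing to a quotient does not decrease $\mu$. For an extension, $\mu$ is at least the smaller of its values on the two factors. Semistability on a curve is preserved by tensor products and finite covers~\cite[\S6.4]{Laz}, so $\mu(\mathcal F\otimes\mathcal G)\geq\mu(\mathcal F)+\mu(\mathcal G)$. For ideals it follows that
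$$
\mu(\fa\fb)\geq\mu(\fa)+\mu(\fb),\qquad\mu(\fa+\fb)\geq\min\{\mu(\fa),\mu(\fb)\}.
$$

A \emph{$C$-ideal} is an ideal $\fa$ with zero set $C$. Let $\ell(\fa)$ be the length of $\cO/\fa$ at the generic point of $C$. Take a log resolution $Y\to M$ of $\fa$, write $\fa\cO_Y=\cO(-D)$, and put $L=-D$. On the normalization of a curve over $C$, the line bundle $L$ is a quotient of the pull-back of $\fa|_C$. Hence
\begin{equation}\label{nef}
L-\mu(\fa)h\ \text{ is nef on every component of }D.
\end{equation}
Define $e(\fa)=D\cdot h\cdot L^{d-1}$ and $V(\fa)=D\cdot L^d$. The Riemann--Roch theorem on the exceptional divisor of the blow-up of $\fa$ gives
\begin{equation}\label{RR}
\ell(\fa^n)=\frac{e(\fa)}{d!}n^d+O(n^{d-1}),\qquad\chi(\cO/\fa^n)=\frac{V(\fa)}{(d+1)!}n^{d+1}+O(n^d).
\end{equation}
Thus $e(\fa)$ is the multiplicity of $\fa$ at the generic point of $C$, and so $e(\fa)\geq\ell(\fa)$.

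\begin{lemma}\label{crit}
\begin{enumerate}
\item[(a)] $C$ is exceptional if and only if some $C$-ideal $\fa$ has $\mu(\fa)>0$.
\item[(b)] If $C'$ is exceptional in a cover $M'$ of $M$, then $C$ is exceptional in $M$.
\item[(c)] Let $\widetilde M$ be obtained from $M$ by blowing up a point of $C$. Let $\fb$ be a $C$-ideal on $\widetilde M$ that contains the $n$-th power of the ideal of $C$. If $\mu(\fb)>n$, then $C$ is exceptional in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\mu(\fa)>0$, the normal linear space of $\fa$ is weakly negative, and $C$ is exceptional by Grauert's criterion~\cite[\S3, Satz 8]{Gr}. Conversely, let $C$ be exceptional, and let $\Lambda$ be a line bundle of negative degree on $C$. Cartan's Theorem A on the contraction gives finitely many sections of $\Lambda$ with common zero set $C$. They generate a $C$-ideal that is a quotient of a sum of copies of $\Lambda^{-1}$, so it has $\mu>0$.

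(b) Take sections $s_j$ of the pull-back of $H^{-1}$ with common zero set $C'$. The norm of $\sum x_js_j$ is a polynomial in the $x_j$. Its coefficients are sections of a negative power of $H$ with common zero set $C$, so (a) applies.

(c) Near the blown-up point, $\fb$ is generated by polynomials in $w/z$ of degree at most $n$, among which we include all monomials of degree $n$. Multiplied by $z^n$, they become holomorphic on $M$. Let $\fa$ be the $C$-ideal on $M$ that they generate near this point and that equals $\fb$ elsewhere. Modulo torsion, $\fa|_C$ is $\fb|_C$ twisted by $-n$ times the point. So $\mu(\fa)=\mu(\fb)-n>0$.
\end{proof}

\begin{lemma}\label{chi}
Let $\fb$ be a $C$-ideal with $\mu(\fb)\geq0$. There is a constant $K$ such that $\chi(\fb^n/\fa)\geq-K\ell(\fa)$ for all $n\geq0$ and all $C$-ideals $\fa\subset\fb^n$.
\end{lemma}

\begin{proof}
Suppose that $\cI^s\subset\fb$. Filter $\fb^n/\fa$ by the images of the ideals $\cI^i\fb^j+\fb^{j+1}$, where $j\geq n$ and $0\leq i\leq s$. Each graded piece is a quotient of some $S^iN_C^*\otimes(\fb|_C)^{\otimes j}$ with $i<s$. Its slopes are thus bounded below independently of $j$. The ranks of the pieces add up to at most $\ell(\fa)$, and the Riemann--Roch theorem on $C$ gives the assertion.
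\end{proof}

The next proposition uses the subadditivity of multiplier ideals~\cite{DEL} in the manner of Ein--Lazarsfeld--Smith~\cite{ELS}.

\begin{prop}\label{ideal}
Let $C$ be exceptional, and let $c\geq\max\{1,\,g-1-\deg N_C\}$ be an integer. Then there is a $C$-ideal $\fb$ such that $\cO/\fb$ has no embedded points and
$$
\mu(\fb)\geq c,\qquad V(\fb)\leq(d+1)2^{d+1}c\,e(\fb).
$$
\end{prop}

\begin{proof}
Let $t$ be a positive integer. The ideals with $\mu\geq t$ are closed under sums, and by Lemma~\ref{crit}\,(a) they include a $C$-ideal. By the Noetherian property there is a largest one, $\fa_t$. It is a $C$-ideal, because an ideal that is trivial at the generic point of $C$ has $\mu\leq0$.

By maximality, $\cO/\fa_t$ has no non-zero subsheaf with $\mu\geq t$. So it has no embedded points, and $H^0(\cO/\fa_t\otimes H^{-t})=0$. The latter gives
\begin{equation}\label{slope}
\chi(\cO/\fa_t)\leq t\,\ell(\fa_t).
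\end{equation}
Put $\fb=\fa_c$. We claim that
\begin{equation}\label{sandwich}
\fb^{2n}\subset\fa_{2cn}\subset\fb^n\qquad\text{for all }n\geq1.
\end{equation}
The first inclusion follows from maximality. For the second, let $\cJ=\cJ(\fa_{2cn}^{1/n})$ be the multiplier ideal, and let $\varrho$ be the contraction of $C$. It is projective, since $H$ is ample on $C$. On a log resolution of $\fa_{2cn}$, the class $L/n-2ch$ is nef over the contraction by \eqref{nef}. It is relatively big because the morphism is bimeromorphic. The relative Kawamata--Viehweg theorem for complex spaces~\cite{Na1} then gives
$$
R^1\varrho_*(K_M\otimes H^{-2c}\otimes\cJ)=0.
$$
The fibers of $\varrho$ have dimension at most one. Hence $H^1(C,K_M\otimes H^{-2c}\otimes\mathcal Q)=0$ for every quotient $\mathcal Q$ of $\cJ|_C$. Since $K_M\cdot C=2g-2-\deg N_C$, the Riemann--Roch theorem yields
$$
\mu(\cJ)\geq2c-(g-1-\deg N_C)\geq c.
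$$
Thus $\cJ\subset\fb$. By subadditivity, $\fa_{2cn}\subset\cJ(\fa_{2cn})\subset\cJ^n\subset\fb^n$. This proves \eqref{sandwich}.

From \eqref{slope}, \eqref{sandwich} and Lemma~\ref{chi}, we obtain
$$
\chi(\cO/\fb^n)=\chi(\cO/\fa_{2cn})-\chi(\fb^n/\fa_{2cn})\leq(2cn+K)\,\ell(\fb^{2n}).
$$
Letting $n\to\infty$ and using \eqref{RR} gives the bound on $V(\fb)$.
\end{proof}

\section{Hypersurfaces in perturbed coordinates}

In this section, we work at the origin of $\C^d$, $d\geq2$, with coordinates $v$ and maximal ideal $\fm$. Fix an integer $r\geq1$ and integers
\begin{equation}\label{expo}
n_1=1,\qquad n_j>r\,n_{j-1}\quad(2\leq j\leq d).
\end{equation}
Consider the polynomial automorphisms
$$
\tau_\lambda(v)=(v_1,\ v_2+\lambda v_1^{n_2},\ \dots,\ v_d+\lambda v_1^{n_d}),\qquad\lambda\in\C.
$$
For a prime divisor $R$ over the origin, let $A(R)$ be its log discrepancy. That is, $A(R)-1$ is the order of $dv_1\wedge\dots\wedge dv_d$ along $R$.

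\begin{lemma}\label{contact}
Suppose that $\ord_Rv_1=\ord_R\fm$. Then, for all but finitely many $\lambda$, every non-zero polynomial $P$ satisfies
$$
\ord_R(P\circ\tau_\lambda)\leq\Bigl(\frac{A(R)}r+n_d\ord_R\fm\Bigr)\deg P.
$$
\end{lemma}

\begin{proof}
We first treat the polynomials of degree at most $r$. Let $\mathfrak n$ be the ideal of germs whose order along $R$ exceeds $rn_d\ord_R\fm$. For $s\in\C$, consider the linear mapping
$$
P\longmapsto P(v_1,\ v_1^{n_2}+sv_2,\ \dots,\ v_1^{n_d}+sv_d)\bmod\mathfrak n
$$
on the space of these polynomials. By \eqref{expo}, for $s=0$ it sends distinct monomials to distinct powers of $v_1$, with exponents at most $rn_d$. So it is injective for $s=0$, and hence for all but finitely many $s$. Put $s=1/\lambda$ and rescale the last $d-1$ variables of $P$. For all but finitely many $\lambda$, we get
\begin{equation}\label{low}
\ord_R(P\circ\tau_\lambda)\leq rn_d\ord_R\fm\qquad\text{if }P\neq0\text{ and }\deg P\leq r.
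\end{equation}

We reduce the general case to \eqref{low} by the argument of Skoda and Waldschmidt, in the form given by Esnault--Viehweg~\cite{EV}. Let $P$ have degree $n\geq1$, and let $\cJ$ be the multiplier ideal of $\frac rn\operatorname{div}P$ on $\PP^d$. By Nadel's theorem~\cite[Thm.~9.4.8]{Laz}, the sheaf $\cO(r-i)\otimes\cJ$ has no higher cohomology for $i\leq d$. So $\cO(r)\otimes\cJ$ is globally generated by Mumford's theorem. Thus $\cJ$ contains a non-zero polynomial $P'$ of degree at most $r$. By the definition of $\cJ$,
$$
\ord_R(P'\circ\tau_\lambda)>\frac rn\ord_R(P\circ\tau_\lambda)-A(R).
$$
We conclude by applying \eqref{low} to $P'$.
\end{proof}

\begin{prop}\label{local}
Let $\fq$ be an $\fm$-primary ideal of multiplicity $e(\fq)$. After a general linear change of $v$, the following holds for all but finitely many $\lambda$.

Embed $\C^d$ in $\PP^d$ by the affine coordinates $\tau_\lambda(v)$. Let $B'\to\PP^d$ be a smooth projective modification, isomorphic away from the origin, with $\fq\cO_{B'}=\cO(L)$ for a divisor $L$. Let $\Theta$ be an effective real divisor over the origin, and suppose that $\nu\cO(1)-\Theta$ is pseudoeffective for some $\nu>0$. Then
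$$
\Theta\cdot L^{d-1}\leq\nu\Bigl(\frac dr\,e(\fq)+n_d\,e(\fq)^{1-1/d}\Bigr).
$$
\end{prop}

\begin{proof}
For a prime divisor $R\subset B'$ over the origin, put $\beta_R=R\cdot L^{d-1}\geq0$. The divisors with $\beta_R>0$ define the Rees valuations of $\fq$. These are finite in number and do not depend on $B'$ or $\lambda$. A general $v_1$ satisfies the hypothesis of Lemma~\ref{contact} for all of them. We exclude the finitely many $\lambda$ for which its conclusion fails.

Let $\beta_R>0$. We first show that
\begin{equation}\label{rees}
A(R)\leq d\,\ord_R\fq.
\end{equation}
The generators of $\fq$ define a generically finite mapping on $R$. So there are $f_1,\dots,f_d\in\fq$ such that $\ord_Rf_1=\ord_R\fq$ and the functions $f_j/f_1$, $j\geq2$, are algebraically independent on $R$. The form
$$
df_1\wedge\dots\wedge df_d=f_1^{d-1}\,df_1\wedge d(f_2/f_1)\wedge\dots\wedge d(f_d/f_1)
$$
has order exactly $d\ord_R\fq-1$ along $R$. It is a holomorphic multiple of $dv_1\wedge\dots\wedge dv_d$, which gives \eqref{rees}.

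For $\nu'>\nu$, the class $\nu'\cO(1)-\Theta$ is big. Hence, for some $n\geq1$, there is a non-zero polynomial $P$ of degree at most $n$ with $\ord_R(P\circ\tau_\lambda)\geq(n/\nu')\ord_R\Theta$ for all $R$ over the origin. Apply Lemma~\ref{contact} and \eqref{rees}, and let $\nu'\to\nu$. This gives
$$
\ord_R\Theta\leq\nu\Bigl(\frac dr\ord_R\fq+n_d\ord_R\fm\Bigr)\qquad\text{if }\beta_R>0.
$$
Multiply by $\beta_R$ and sum over $R$. We have $\sum\beta_R\ord_R\fq=e(\fq)$. The sum $\sum\beta_R\ord_R\fm$ is the mixed multiplicity $e(\fm,\fq,\dots,\fq)$. It is at most $e(\fq)^{1-1/d}$ by the inequality of Teissier and Rees--Sharp~\cite[\S1.6]{Laz}.
\end{proof}

\section{Density of concave neighborhoods}

In this section, we prove Theorem~\ref{structure}\,(c). If $d=1$ and $M$ is not semi-negative, then $\deg N_C>0$ and $M$ itself is concave. For $d\geq2$ we have a more precise statement.

\begin{thm}\label{reglue}
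Suppose that $d\geq2$ and that $M$ is not semi-negative, and let $m\geq1$. There exist coordinates $(z,w)$ at a point $p\in C$, in which $C=\{w=0\}$, an integer $k\geq1$, and integers $n_2,\dots,n_d>m$ congruent to $1$ modulo $k$, with the following property. Let $M_\lambda$ be obtained from $M$ by replacing a small chart at $p$ with a chart $(z,w^*)$, glued along an annulus by
\begin{equation}\label{glue}
w_1^*=w_1,\qquad w_j^*=w_j+\lambda z^{-(n_j-1)/k}w_1^{n_j}\quad(2\leq j\leq d).
\end{equation}
Then $M_\lambda$ is concave for all but finitely many $\lambda\in\C$.
\end{thm}

Since $n_j>m$, every $M_\lambda$ agrees with $M$ to order $m$.

\begin{proof}
By assumption, there are a cover $M'\to M$ of some degree $k$ and a totally ramified point $p'$ whose blow-up gives a neighborhood $M_1$ in which the curve is not exceptional. Let $p\in C$ be the image of $p'$, and choose coordinates at $p$ in which the cover is $z=u^k$. Then $M_1$ has coordinates $(u,v)$ at the point $p_1$ over $p$, where $v=w/u$.

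\smallskip
\emph{Step 1: a barely exceptional neighborhood.} Let $q\geq2$. Take a cyclic cover of $M_1$ of degree $q$, branched at two points that differ from $p_1$ and from the ramification points of $M'\to M$. By Lemma~\ref{crit}\,(b), the curve is still not exceptional. Now blow up distinct points of the curve, not lying over $p_1$, one at a time. Stop as soon as the curve becomes exceptional, and call the result $(\widetilde M,\widetilde C)$.

Each blow-up raises the least slope of the conormal bundle by one. So by Lemma~\ref{crit}\,(a) the number of blow-ups is $O(q)$. The genus of $\widetilde C$ and the degree of its normal bundle are then $O(q)$ as well. Hence Proposition~\ref{ideal} applies to $\widetilde M$ with $c=c_0q$, where the integer $c_0\geq1$ depends only on $M_1$. Let $\fb$ be the resulting ideal, and write $e=e(\fb)$ and $V=V(\fb)$.

Since $\cO/\fb$ has no embedded points, $\fb$ contains the $\ell(\fb)$-th power of the ideal of $\widetilde C$. The curve was not exceptional before the last blow-up, so Lemma~\ref{crit}\,(c) gives $\ell(\fb)\geq\mu(\fb)\geq q$. With $c_1=(d+1)2^{d+1}c_0$, we therefore have
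\begin{equation}\label{eV}
e\geq q,\qquad V\leq c_1qe.
\end{equation}

Let $P_1,\dots,P_q\in\widetilde C$ be the points over $p_1$. We use $(u,v)$ as coordinates at each of them. Let $\fq_a$ be the restriction of $\fb$ to $\{u=0\}$ at $P_a$. As $\cO/\fb$ is flat over the $u$-disc, $\fq_a$ has colength $\ell(\fb)$. Lech's inequality~\cite{Le} bounds the multiplicity by $d!$ times the colength, so
\begin{equation}\label{lech}
e(\fq_a)\leq d!\,\ell(\fb)\leq d!\,e.
\end{equation}

\smallskip
\emph{Step 2: the choice of constants.} First choose $r\geq2c_1d\cdot d!$. Next choose $n_j>m$ congruent to $1$ modulo $k$ and satisfying \eqref{expo}. These choices do not involve $q$. Since $e\geq q$, we can then fix $q$ so large that
\begin{equation}\label{theta}
c_1\theta<e,\qquad\text{where}\quad\theta=\frac dr\,d!\,e+n_d(d!\,e)^{1-1/d}.
\end{equation}
Finally, make a general linear change of $w$, and take any $\lambda$ for which Proposition~\ref{local} holds for $\fq_1,\dots,\fq_q$. We assume that $M_\lambda$ is not concave and derive a contradiction.

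\smallskip
\emph{Step 3: a model of $M_\lambda$.} Perform on $M_\lambda$ the same covers and blow-ups as on $M$, keeping now the whole exceptional divisors. In terms of $v^*=w^*/u$, the gluing \eqref{glue} reads
$$
v^*=\tau_\lambda(v).
$$
This is holomorphic at $u=0$. Thus the germ along the strict transform of the curve is $\widetilde M$, \emph{independently of $\lambda$}. The only change is that the exceptional divisor $B_a\cong\PP^d$ through $P_a$ has affine coordinates $\tau_\lambda(v)$ instead of $v$.

By further blow-ups with centers over $\widetilde C$, we obtain a model $Y\to M_\lambda$ with $\fb\cO_Y=\cO(-D)$. Let $E_i$ denote the components over $\widetilde C$, so that $D=\sum b_iE_i$ with all $b_i>0$. Put $L=-D$, which is nef on each $E_i$ by \eqref{nef}. From now on, $h$ is the class of the pull-back of a point of $\widetilde C$. Let $B_a'$ and $B_a^*$ be the strict and total transforms of $B_a$. Then $B_a^*|_{E_i}$ has class $h$.

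Apply Lemma~\ref{kkm}\,(b) to the components $E_i$ and $B'_a$. We obtain a divisor
$$
G=G_0+\sum_{a=1}^q\nu_aB_a^*,\qquad G_0=\sum\gamma_iE_i,\qquad\nu_a>0,
$$
such that $-G$ is pseudoeffective on each of them. With $\nu=\sum\nu_a$, this means that
\begin{align}
-G_0|_{E_i}-\nu h&\quad\text{is pseudoeffective on }E_i,\label{psefE}\\
\nu_a\cO(1)-G_0|_{B'_a}&\quad\text{is pseudoeffective on }B'_a.\label{psefB}
\end{align}

All $\gamma_i$ are positive. Otherwise there is $t\geq0$ such that $G_1=G_0+tD$ is effective and has a zero coefficient. Since $L$ is nef, $G_1$ also satisfies \eqref{psefE}. On a component $E_i$ where $G_1$ has coefficient zero, $G_1|_{E_i}$ is effective and $h$ is nef, so both are numerically trivial. Then $G_1$ has coefficient zero on all components meeting $E_i$. By connectedness, $h$ is trivial on every $E_i$, which is absurd.

\smallskip
\emph{Step 4: a lower bound.} Define
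$$
\sigma_{ij}=E_i\cdot E_j\cdot L^{d-1},\qquad\sigma_i=E_i\cdot h\cdot L^{d-1},\qquad\Sigma=\sum_i\gamma_i\sigma_i.
$$
Then $\sigma_i\geq0$, and $\sigma_{ij}=\sigma_{ji}\geq0$ for $i\neq j$. We also have $\sum b_i\sigma_i=e$ and $\sum\sigma_{ij}b_ib_j=-V$. Intersecting \eqref{psefE} with $L^{d-1}$ gives
\begin{equation}\label{discrete}
\sum_j\sigma_{ij}\gamma_j+\nu\sigma_i\leq0.
\end{equation}
Multiply \eqref{discrete} by $b_i^2/\gamma_i$ and sum over $i$. Since $b_i^2\gamma_j/\gamma_i+b_j^2\gamma_i/\gamma_j\geq2b_ib_j$, we get $\nu\sum\sigma_ib_i^2/\gamma_i\leq V$. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{lower}
\nu e^2\leq V\Sigma.
\end{equation}

\smallskip
\emph{Step 5: an upper bound.} Choose $a$ with $\nu_a\leq\nu/q$. The divisor $B_a^*-B_a'$ is a non-negative combination of components $E_i$ lying over $P_a$. For these $\sigma_i=0$, so $G_0\cdot E_i\cdot L^{d-1}\leq0$ by \eqref{discrete}. Hence
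$$
\Sigma=G_0\cdot B_a^*\cdot L^{d-1}\leq G_0\cdot B_a'\cdot L^{d-1}.
$$
On $B_a'$ we have $\fq_a\cO_{B'_a}=\cO(L|_{B'_a})$. By \eqref{psefB}, Proposition~\ref{local} applies with $\Theta=G_0|_{B'_a}$. Together with \eqref{lech}, it gives
$$
\Sigma\leq\nu_a\theta\leq\nu\theta/q.
$$
Combining this with \eqref{lower} and \eqref{eV}, we find $\nu e^2\leq c_1\theta\nu e$. This contradicts \eqref{theta}.
\end{proof}

\section{Normal bundles and examples}

We now read off from the normal bundle that a neighborhood is not semi-negative, and we draw the consequences.

\subsection{The generic formal principle}
The following inequality is of the type proved by Nakayama~\cite{Na2} and Ando~\cite{An}. We include the short proof of the form that we need.

\begin{prop}\label{NA}
If $C$ is exceptional, then $\deg F+\deg N_C\leq0$ for every subbundle $F\subset N_C$.
\end{prop}

\begin{proof}
Let $\mathcal K\subset\cI$ be the preimage of $(N_C/F)^*\subset\cI/\cI^2$, and put $\mathfrak d_n=\sum_{i+2j\geq n}\cI^i\mathcal K^j$. In adapted coordinates, $\mathfrak d_n$ is generated by the monomials in $w$ of weight at least $n$, where the variables along $F$ have weight $1$ and the others have weight $2$. So $\cO/\mathfrak d_n$ has a filtration with quotients $S^iF^*\otimes S^j(N_C/F)^*$, $i+2j<n$. Among the monomials of weight less than $n$, the mean exponent of a variable of weight $\omega$ is asymptotic to $n/((d+1)\omega)$. Therefore
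$$
\chi(\cO/\mathfrak d_n)=-\frac{n\,\ell(\mathfrak d_n)}{2(d+1)}\bigl(\deg F+\deg N_C+o(1)\bigr).
$$
By Lemma~\ref{crit}\,(a) and Lemma~\ref{chi}, the left side is at least $-K\ell(\mathfrak d_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ have normal bundle $N$. Take a cyclic cover of degree $k=2d+1$ and blow up a totally ramified point. The left side of \eqref{ineq} is replaced by
$$
k(\deg F+\deg N)-\rank F-d>0.
$$
By Proposition~\ref{NA}, the curve is not exceptional. So no neighborhood with normal bundle $N$ is semi-negative, and Theorem~\ref{structure} applies.
\end{proof}

Even when \eqref{ineq} fails, one positive direction suffices to produce an open set of concave neighborhoods.

\begin{cor}
Let $N$ have a subbundle $F$ of positive degree. For every $m$, there is a non-empty open set of neighborhoods that agree to order $m$ with the total space of $N$ and satisfy the formal principle with convergence.
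\end{cor}

\begin{proof}
Take a cyclic cover of degree $k>\rank F$ branched along two fibers of $N$, and blow up a ramification point. In the strict transform of the pull-back of $F$, the curve has a normal bundle of degree $k\deg F-\rank F>0$. By Proposition~\ref{NA} it is not exceptional there, and hence not in the ambient manifold. So the total space of $N$ is not semi-negative, and we apply Theorem~\ref{structure}.
\end{proof}

\subsection{Classification}
Fix $T_CM=TM|_C$, and consider equivalences that are tangent to the identity along $C$. In~\cite[\S2]{GS2}, Gong and Stolovitch assign to each neighborhood a sequence of formal invariants $c^j\in H^1(C,T_CM\otimes S^jN_C^*)$, $j\geq2$. By construction, two neighborhoods with the same invariants are equivalent to every finite order.

\begin{cor}\label{classif}
The invariants $(c^2,c^3,\dots)$ define an injective mapping from the set of holomorphic equivalence classes of concave neighborhoods into
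$$
\prod_{j\geq2}H^1(C,T_CM\otimes S^jN_C^*).
$$
When $N_C$ satisfies \eqref{ineq}, they therefore classify an open and dense set of neighborhoods.
\end{cor}

\begin{proof}
Let $M$ and $M^*$ be concave with the same invariants, and let $X_m\neq\emptyset$ be the set of equivalences of order $m$ between them. It is a principal homogeneous space under the unipotent algebraic group of self-equivalences of $M$ of order $m$. The images of the sets $X_{m'}$ in $X_m$, for $m'\geq m$, form a decreasing sequence of orbits of closed subgroups. This sequence stabilizes, so $\varprojlim X_m$ is not empty. An element of the limit is a formal equivalence, and it converges by Theorem~\ref{structure}\,(a).
\end{proof}

\subsection{Two examples}
The total space of $N=\cO(1)\oplus\cO(-1)$ on $\PP^1$ carries a non-zero holomorphic function $\varphi$ that is linear on the fibers. The fiberwise dilation
$$
\xi\longmapsto\Bigl(1+\sum_{n\geq1}n!\,\varphi(\xi)^n\Bigr)\xi
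$$
is a divergent formal automorphism. Thus the conclusion of Theorem~\ref{main} does not hold for all neighborhoods.

Laufer~\cite{La} constructed an exceptional rational curve with normal bundle $\cO(1)\oplus\cO(-3)$. By Lemma~\ref{crit}\,(a), the curve is exceptional in every neighborhood that agrees with his to a sufficiently high order. Such a neighborhood carries a non-zero function $\varphi$ vanishing on $C$, and hence the divergent formal function $\sum n!\,\varphi^n$. So it is not concave. Thus a hypothesis such as \eqref{ineq} is needed for the density of concave neighborhoods, although in this example the formal principle still holds by~\cite{HR}.

\end{document}
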